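\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amscd}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Quadratic twists of large discriminant]{On the nonvanishing of quadratic twists of large discriminant}
\author{Claude}
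\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound, uniformly in the fundamental discriminant $D$, the number of level one Hecke eigenforms $f$ of weight $2k$ for which $L(f\otimes\chi_D,s)$ has sign $+1$ and vanishes at the centre. The bound is $13\lambda(D)\sqrt{k}$, where $\lambda(D)$ measures how close the odd primes dividing $D$ are to $\pm1$ in the $2$-adic topology. It follows that $100\%$ of these central values are nonzero as $k\to\infty$. This holds for every $D=o(k)$, for almost all $\abs{D}\leq\exp\exp(k^{1/2-\varepsilon})$, and for almost all prime discriminants up to any bound $X\geq k$. Using congruences modulo odd primes, we also show that for large $k$ at least one central value is nonzero whenever $\abs{D}\leq\exp(\frac25\sqrt{k})$. More generally, we prove that Poincar\'e series of half-integral weight, and Siegel Poincar\'e series of any fixed degree, are nonzero in ranges of this shape.
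\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A central value of an $L$-function is expected to vanish only rarely, unless the sign of the functional equation forces it to. For families of modular forms of growing weight, the density conjectures of Katz and Sarnak \cite{KS} predict that $100\%$ of the central values with sign $+1$ are nonzero. This paper concerns the quadratic twists of forms of level one. We ask whether the prediction holds for them, and how large the twist may be in comparison with the weight.

Let $\cB_{2k}$ be the set of normalized cuspidal Hecke eigenforms of weight $2k$ for $\SL_2(\ZZ)$, so that $\abs{\cB_{2k}}=k/6+O(1)$. Let $D$ be a fundamental discriminant, possibly $1$, with quadratic character $\chi_D$. For $f\in\cB_{2k}$ the function $L(f\otimes\chi_D,s)$ has centre $s=k$, and its sign is that of $(-1)^kD$. We call $D$ \emph{admissible} if $(-1)^kD>0$, and we then put
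\[
Z(k,D):=\#\{f\in\cB_{2k}\mid L(f\otimes\chi_D,k)=0\}.
\]
The prediction is that $Z(k,D)=o(k)$.

The usual approach is through mollified moments. After an additional average over the weight, Iwaniec and Sarnak \cite{IS} showed that asymptotically at least half of the central values are nonzero, for twists of small conductor. In the untwisted case the generalized Riemann hypothesis raises this proportion to $9/16$ \cite{ILS}. For an individual weight, again without a twist, Luo \cite{Luo} obtained a positive proportion and Balkanova and Frolenkov \cite{BF} obtained $1/5$. Such methods need the conductor to be at most a fixed power of the size of the family.

When $D$ is large it is already a problem to find one nonzero value. By the theorem of Waldspurger \cite{Wal}, in the form given by Kohnen and Zagier \cite{KZ}, this amounts to showing that a Poincar\'e series $P_{k,\abs{D}}$ of weight $k+\frac12$ is not identically zero. In integral weight the corresponding question goes back to Poincar\'e, and Rankin \cite{Rankin} proved nonvanishing for indices up to $k^{2-\varepsilon}$. For Jacobi and Siegel forms see \cite{Das,KST,DS}. As far as we know, the ranges previously obtained in half-integral weight and in higher degree are likewise bounded by a power of the weight.

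Our arguments use congruences instead, and these are insensitive to the size of the conductor. For an odd prime $p$, let $2^{e(p)}$ be the largest power of $2$ dividing $(p^2-1)/8$, and set
\[
\lambda(D):=\sum_{\substack{p\mid D\\ p\text{ odd}}}\min\left(2^{e(p)},\tfrac32\sqrt{p}\right).
\]
For example, a prime $p\equiv\pm3\pmod 8$ contributes $1$ to this sum, however large it is.

\begin{thm}\label{t:main}
Let $k\geq 3$ and let $D$ be admissible.
\begin{enumerate}
\item We have
\[
Z(k,D)\leq 13\,\lambda(D)\sqrt{k}.
\]
\item If $k$ exceeds an absolute constant and $\abs{D}\leq\exp(\frac25\sqrt{k})$, then $L(f\otimes\chi_D,k)\neq0$ for some $f\in\cB_{2k}$. More generally, $P_{k,n}\neq0$ for every positive integer $n\leq\exp(\frac25\sqrt{k})$ with $(-1)^kn\equiv0,1\pmod4$.
\end{enumerate}
\end{thm}

For $k\geq8$ the set $\cB_{2k}$ is nonempty, and we write $z(k,D):=Z(k,D)/\abs{\cB_{2k}}$ for the proportion of vanishing values.

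\begin{cor}\label{c:main}
Let $k\geq8$ and let $D$ run over admissible discriminants. With absolute implied constants,
\begin{align}
z(k,D)&\ll\sqrt{\abs{D}/k},\label{eq:each}\\
\frac1X\sum_{\abs{D}\leq X}z(k,D)&\ll\frac{\log k}{\sqrt{k}}\,\log\log X &&(X\geq10),\label{eq:all}\\
\frac{1}{\pi(X)}\sum_{\substack{\abs{D}\leq X\\ \abs{D}\text{ prime}}}z(k,D)&\ll\frac{\log k}{\sqrt{k}} &&(X\geq k).\label{eq:primes}
\end{align}
\end{cor}

The bound \eqref{eq:each} proves the predicted $100\%$ nonvanishing for every quadratic twist, with a power saving and no average over the weight. By \eqref{eq:all}, the same conclusion holds for almost all $\abs{D}\leq\exp\exp(k^{1/2-\varepsilon})$. In \eqref{eq:primes} there is no upper limit on $X$, so one may fix the weight and let $X$ tend to infinity. Simultaneous nonvanishing also follows. Taking $X=\sqrt{k}/(\log k)^2$ in \eqref{eq:all}, we see that almost every $f\in\cB_{2k}$ satisfies $L(f\otimes\chi_D,k)\neq0$ for \emph{all} admissible $\abs{D}\leq X$.

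These results have limits. Part (1) is trivial once $D$ has more than $\sqrt{k}$ odd prime factors. Part (2) does not settle the nonvanishing of $P_{k,n}$ for all $n$, which remains open. We also obtain no lower bound for the size of the nonzero values, so there is no application to Landau--Siegel zeros of the kind sought in \cite{IS}.

The proof of part (1) follows the maps
\begin{equation}\label{eq:diagram}
\begin{CD}
V @>{\rho}>> \rho(V)\supseteq\Lambda @>{\bmod 2}>> \FF_2[\Delta].
\end{CD}
\end{equation}
Here $V$ is a rational space of forms of weight $k+\frac12$, of dimension at least $Z(k,D)$, whose coefficients of index $\abs{D}m^2$ all vanish. The map $\rho$ retains only the coefficients whose index is $\abs{D}$ times the square of a $2$-adic unit, and $\Lambda$ is the lattice of integral series in $\rho(V)$. It is important to form this lattice \emph{after} applying $\rho$, so that no dimension is lost on reduction. Modulo $2$ we obtain level one forms of integral weight, of degree $O(k)$ in the discriminant function $\Delta$. We show that they are all annihilated by the Hecke operator $T_d$, where $d$ is the odd part of $\abs{D}$. By the work of Nicolas and Serre \cite{NS1,NS2}, the Hecke algebra modulo $2$ is a power series ring in two variables. A single equation therefore cuts the dimension from order $k$ down to order $\sqrt{k}$. The constant is the order of vanishing of $T_d$, which we bound using Eisenstein series.

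For part (2) we move one fixed Eisenstein series into weight $k+\frac12$ modulo each prime $\ell$ up to about $\sqrt{2k}$. If $P_{k,n}=0$, then all of these primes divide a nonzero integer of size $O(n^{7/2})$.

Both arguments have precedents. Ono and Skinner \cite{OS} studied the twists of a fixed form by passing from half-integral to integral weight modulo $2$. Kohnen \cite{Kohnen99} used a congruence with class numbers modulo $3$ to show that, for fixed even $k\geq6$, a positive proportion of discriminants admit some $f\in\cB_{2k}$ with nonzero twisted central value. The operator that raises the weight in part (2) is the theta operator of Serre and Swinnerton-Dyer \cite{SD}.

Section \ref{s:background} states the results that we quote. In Section \ref{s:mod2} we study reductions modulo $2$ and the kernels of Hecke operators. Section \ref{s:count} proves Theorem \ref{t:main}(1) and Corollary \ref{c:main}, and Section \ref{s:poincare} proves Theorem \ref{t:main}(2). The last section, on which nothing else depends, carries the second argument over to Siegel modular forms.

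\section{Background and notation}\label{s:background}
We write $q=e^{2\pi i\tau}$ and denote by $a_n(F)$ the coefficient of $q^n$ in a series $F$. If $F\in\ZZ[[q]]$, then $\overline{F}$ is its reduction modulo $2$. For even $w\geq2$, the level one Eisenstein series $E_w$ is normalized to have constant term $1$.

\subsection{Forms of half-integral weight}\label{ss:half}
Let $M_{k+1/2}(N,\psi)$ be the space of modular forms of weight $k+\frac12$ on $\Gamma_0(N)$ with character $\psi$, in the sense of Shimura \cite{Shimura}. For $g$ in this space put
\[
g|U:=\sum a_{2n}(g)q^n,\qquad g|V:=\sum a_n(g)q^{2n},\qquad g\otimes\xi:=\sum\xi(n)a_n(g)q^n.
\]
We need the following facts from \cite[\S\S1, 3]{Shimura}. Suppose that $8\mid N$ and that $\xi$ is a primitive quadratic character of conductor $r$. Then
\begin{equation}\label{eq:operators}
\begin{gathered}
g|U\in M_{k+1/2}(N,\psi\chi_8),\qquad g|V\in M_{k+1/2}(2N,\psi\chi_8),\\
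g\otimes\xi\in M_{k+1/2}(Nr^2,\psi).
\end{gathered}
\end{equation}
If $\psi^2=1$, then $g^4$ has weight $4k+2$ and trivial character on $\Gamma_0(N)$.

For $k\geq2$, Kohnen's plus space $M^+_{k+1/2}$ consists of the $g\in M_{k+1/2}(4,1)$ such that $a_n(g)=0$ unless $(-1)^kn\equiv0,1\pmod4$. Its subspace of cusp forms is $S^+_{k+1/2}$. Both spaces have bases in $\ZZ[[q]]$. For odd primes $p$ they carry the Hecke operators
\begin{equation}\label{eq:Tp2}
a_n\bigl(g|T(p^2)\bigr)=a_{p^2n}(g)+\left(\frac{(-1)^kn}{p}\right)p^{k-1}a_n(g)+p^{2k-1}a_{n/p^2}(g).
\end{equation}

\begin{thm}[Kohnen \cite{Kohnen80}, Kohnen--Zagier \cite{KZ}]\label{t:KZ}
The space $S^+_{k+1/2}$ has a basis $(g_f)_{f\in\cB_{2k}}$ with $g_f|T(p^2)=a_p(f)g_f$ for all odd primes $p$. For admissible $D$ and $m\geq1$,
\[
a_{\abs{D}m^2}(g_f)=a_{\abs{D}}(g_f)\sum_{c\mid m}\mu(c)\chi_D(c)c^{k-1}a_{m/c}(f).
\]
Moreover, $a_{\abs{D}}(g_f)=0$ if and only if $L(f\otimes\chi_D,k)=0$.
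\end{thm}

For $n\geq1$ with $(-1)^kn\equiv0,1\pmod4$, let $P_{k,n}$ be the orthogonal projection to $S^+_{k+1/2}$ of the $n$th Poincar\'e series for $\Gamma_0(4)$. The Petersson product $\langle g,P_{k,n}\rangle$ is a fixed nonzero multiple of $a_n(g)$. Hence
\begin{equation}\label{eq:poincare}
P_{k,n}=0\quad\Longleftrightarrow\quad a_n(g)=0\text{ for all }g\in S^+_{k+1/2}.
\end{equation}

We use one analytic result about $L$-values. It is the case $S=\{2,\infty\}$ of \cite[Theorem B]{FH}, and we need no bound on the discriminant that it produces.

\begin{thm}[Friedberg--Hoffstein]\label{t:FH}
Let $f\in\cB_{2k}$ and let $D$ be admissible. There is an admissible $D'$ such that $D'/D$ is a square in $\QQ_2$ and $L(f\otimes\chi_{D'},k)\neq0$.
\end{thm}

\subsection{Cohen's Eisenstein series}\label{ss:cohen}
For $r\geq2$, Cohen \cite{Cohen} constructed a form $\cH_r\in M^+_{r+1/2}$ with rational coefficients and constant term $\zeta(1-2r)$. If $n\geq 1$ and $(-1)^rn=Dm^2$ with $D$ fundamental, then
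\begin{equation}\label{eq:cohen}
a_n(\cH_r)=L(1-r,\chi_D)\sum_{c\mid m}\mu(c)\chi_D(c)c^{r-1}\sigma_{2r-1}(m/c).
\end{equation}
By \cite{Kohnen80} we have $M^+_{r+1/2}=\CC\cH_r\oplus S^+_{r+1/2}$. In particular, a form in the plus space with constant term zero is a cusp form.

\begin{lem}\label{l:cohen}
If $n\geq1$ and $(-1)^rn\equiv0,1\pmod4$, then $0<\abs{a_n(\cH_r)}\ll_r n^{r-1/2}$.
\end{lem}
\begin{proof}
Since $\chi_D(-1)=(-1)^r$, the functional equation gives $0<\abs{L(1-r,\chi_D)}\ll_r\abs{D}^{r-1/2}$. The sum in \eqref{eq:cohen} is multiplicative in $m$, and at $m=p^i$ with $i\geq 1$ it equals
\[
\sigma_{2r-1}(p^i)-\chi_D(p)p^{r-1}\sigma_{2r-1}(p^{i-1})>0.
\]
For every $m$ it is at most $\zeta(r)\zeta(2r-1)m^{2r-1}$.
\end{proof}

\subsection{The Hecke algebra modulo $2$}\label{ss:NS}
From now on $\Delta$ denotes the reduction of the discriminant function,
\[
\Delta=\sum_{n\geq0}q^{(2n+1)^2}\in\FF_2[[q]].
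\]
The series $\Delta^a$ is supported on exponents congruent to $a$ modulo $8$. Let $\cF$ be the span of the odd powers of $\Delta$. Thus $\cF$ consists of the polynomials in $\Delta$ that are supported on odd exponents. For odd $n$ the Hecke operator $T_n$ acts on $\cF$ by
\begin{equation}\label{eq:Tn}
a_m(T_nh)=\sum_{c\mid(m,n)}a_{mn/c^2}(h).
\end{equation}
These operators satisfy $T_{mn}=T_mT_n$ for coprime $m$ and $n$, and $T_pT_{p^i}=T_{p^{i+1}}+T_{p^{i-1}}$ for $i\geq1$. Each $T_p$ is locally nilpotent. So $\cF$ is a module over the ring
\[
\TT:=\FF_2[[x,y]],
\]
with $x$ acting as $T_3$ and $y$ as $T_5$. We put $\fm:=(x,y)$.

\begin{thm}[Nicolas--Serre \cite{NS1,NS2}; see also \cite{GG}]\label{t:NS}
\leavevmode
\begin{enumerate}
\item[(a)] For each odd $n$ there is a unique element of $\TT$ that acts on $\cF$ as $T_n$.
\item[(b)] For each odd $a\geq1$ there is a positive integer $G<\frac32\sqrt{a}$ such that $\fm^G\Delta^a=0$.
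\end{enumerate}
\end{thm}

We identify $T_n$ with the element given by (a).

\section{Kernels of Hecke operators modulo $2$}\label{s:mod2}

\subsection{Forms of $2$-power level}
It is well known that a form of $2$-power level is congruent modulo $2$ to a form of level one. We need this with a bound for the degree.

\begin{lem}\label{l:level}
Let $s\geq1$, let $w\geq0$ be even, and let $F\in\ZZ[[q]]$ be a modular form of weight $w$ on $\Gamma_0(2^s)$. Then $\overline{F}$ is a polynomial in $\Delta$ of degree at most $2^{s-3}w$.
\end{lem}
\begin{proof}
Suppose first that $s=1$. The forms
\[
A=2E_2(2\tau)-E_2(\tau)=1+24q+\cdots,\qquad B=\frac{\eta(2\tau)^{16}}{\eta(\tau)^8}=q+8q^2+\cdots
\]
have weights $2$ and $4$ on $\Gamma_0(2)$. They have integer coefficients, with $\overline{A}=1$ and $\overline{B}=\Delta$. The space of weight $w$ has dimension $\lfloor w/4\rfloor+1$. The forms $A^{w/2-2i}B^i=q^i+\cdots$ for $0\leq i\leq w/4$ are therefore a $\ZZ$-basis for its integral elements, which proves the case $s=1$.

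Now let $s\geq2$. The diagonal entries of a matrix in $\Gamma_0(2^{s-1})$ are odd, so the upper right entry modulo $2$ defines a homomorphism from this group onto $\ZZ/2\ZZ$. The function $F(\tau/2)$ is modular of weight $w$ for its kernel. Taking the norm, we find that
\[
F_1(\tau):=F\left(\frac{\tau}{2}\right)F\left(\frac{\tau+1}{2}\right)
\]
is a form of weight $2w$ on $\Gamma_0(2^{s-1})$. It lies in $\ZZ[[q]]$, and
\[
F_1\equiv\Bigl(\sum a_n(F)q^{n/2}\Bigr)^2\equiv F\pmod2.
\]
The lemma follows by induction on $s$.
\end{proof}

\subsection{Coefficients in a square class}
The next lemma converts the vanishing of a twisted central value into an equation in $\TT$.

\begin{lem}\label{l:square}
Let $d\geq1$ be odd and squarefree, and let $h\in\cF$ be supported on exponents congruent to $d$ modulo $8$. If $a_{dm^2}(h)=0$ for all odd $m$, then $T_dh=0$.
\end{lem}
\begin{proof}
By \eqref{eq:Tn}, the operator $T_n$ takes a series supported on the class $i$ modulo $8$ to one supported on the class $ni$. So $u:=T_dh$ is supported on the class $1$. A squarefree divisor of $m^2$ divides $m$. Hence for odd $m$,
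\begin{equation}\label{eq:squares}
a_1(T_{m^2}u)=a_{m^2}(u)=\sum_{c\mid(m,d)}a_{d(m/c)^2}(h)=0.
\end{equation}

We claim that $a_1(T_3^iT_5^ju)=0$ for all $i,j\geq0$. The series $T_3^iT_5^ju$ is supported on the class $3^i5^j$, and this class is $1$ only if $i$ and $j$ are both even. In that case the Hecke relations express $T_3^iT_5^j$ as a sum of operators $T_{m^2}$, and the claim follows from \eqref{eq:squares}.

By Theorem \ref{t:NS}, every $T_n$ acts on $u$ as a polynomial in $T_3$ and $T_5$. Thus $a_n(u)=a_1(T_nu)=0$ for all odd $n$, and $u=0$.
\end{proof}

\subsection{The order of a Hecke operator}
\begin{dfn}
The \emph{order} of a nonzero element $t\in\TT$, written $\ord(t)$, is the largest integer $r$ with $t\in\fm^r$.
\end{dfn}

Since $\TT$ is a power series ring over a field, $\ord(tt')=\ord(t)+\ord(t')$.

\begin{lem}\label{l:kernel}
Let $t\in\TT$ be nonzero, and let $W\subseteq\cF$ be a space of polynomials in $\Delta$ of degree at most $N$. If $tW=0$, then
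\[
\dim W\leq\tfrac32\ord(t)\sqrt{N}.
\]
\end{lem}
\begin{proof}
Put $G=\lfloor\frac32\sqrt{N}\rfloor$. By Theorem \ref{t:NS}(b), the ideal $I=(t)+\fm^G$ annihilates $W$. Each $h\in W$ thus defines a linear form $t'\mapsto a_1(t'h)$ on $\TT/I$. This linear form determines $h$, because its value at $T_n$ is $a_n(h)$. So $\dim W\leq\dim\TT/I$.

Let $t_0$ be the homogeneous part of $t$ of lowest degree. The graded ring of $\TT/I$ for the $\fm$-adic filtration is a quotient of $\FF_2[x,y]/(t_0)$, and it vanishes in degrees $G$ and higher. Each graded piece of $\FF_2[x,y]/(t_0)$ has dimension at most $\ord(t)$. Hence $\dim\TT/I\leq G\ord(t)$.
\end{proof}

To bound the order of $T_p$ we evaluate it on an Eisenstein series. The reductions that occur below are among the abelian forms studied by Bella\"iche \cite{Bel}.

\begin{prop}\label{p:order}
For each odd prime $p$ we have $T_p\neq0$ and
\[
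\ord(T_p)\leq\min\left(2^{e(p)},\tfrac32\sqrt{p}\right).
\]
\end{prop}
\begin{proof}
We have $a_1(T_p\Delta^p)=a_p(\Delta^p)=1$. So $T_p\neq0$, and Theorem \ref{t:NS}(b) gives $\ord(T_p)<\frac32\sqrt{p}$.

For the other bound put $s=e(p)+3$, and let $\zeta$ be a primitive $2^s$th root of unity. Let $\psi$ be the primitive character modulo $2^{s+2}$ with $\psi(-1)=1$ and $\psi(5)=\zeta$. By \cite[Theorem 4.7.1]{Miyake}, the series
\[
E_\psi:=\sum_{n\geq1}\Bigl(\sum_{bc=n}\psi^{-1}(b)\psi(c)\,c\Bigr)q^n
\]
is a modular form of weight $2$ on $\Gamma_0(2^{2s+4})$. It is supported on odd exponents and has $a_1(E_\psi)=1$. For each odd prime $\ell$ it is an eigenform of the Hecke operator at $\ell$, with eigenvalue $\psi^{-1}(\ell)+\ell\psi(\ell)$.

Write $E_\psi=\sum_{0\leq i<2^{s-1}}\zeta^iF_i$ with $F_i\in\ZZ[[q]]$. Each $F_i$ is a linear combination of the Galois conjugates of $E_\psi$, which are Eisenstein series of the same weight and level. Lemma \ref{l:level} therefore gives $\overline{F_i}\in\cF$. Consequently the reduction of $E_\psi$ modulo $2$ lies in $\cF\otimes R$, where
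\[
R:=\ZZ[\zeta]/(2)=\FF_2[u]/\bigl(u^{2^{s-1}}\bigr),\qquad u:=\zeta-1.
\]
It is an eigenvector for $T_3$ and $T_5$ with first coefficient $1$, and it is killed by a power of $\fm$. So $\TT$ acts on it through a ring homomorphism $\varphi\colon\TT\to R$, and
\[
\varphi(T_\ell)=\psi(\ell)+\psi^{-1}(\ell)
\]
for all odd primes $\ell$.

If $\ell\equiv\pm5^a\pmod{2^{s+2}}$, then $\varphi(T_\ell)=\zeta^{-a}(1+\zeta^a)^2$. This shows that $\varphi(\fm)\subseteq u^2R$. Now take $\ell=p$. The $2$-adic valuation of $5^{2a}-1$ exceeds that of $a$ by $3$, so $a$ is $2^{e(p)}$ times an odd number. Hence $\varphi(T_p)$ is a unit times $u^{2^{e(p)+1}}$. This is nonzero, since $2^{e(p)+1}<2^{s-1}$. We conclude that $2\ord(T_p)\leq2^{e(p)+1}$.
\end{proof}

\section{Counting the vanishing twists}\label{s:count}
Fix $k\geq3$ and an admissible $D$. Write $\abs{D}=2^vd$, where $v\in\{0,2,3\}$ and $d$ is odd and squarefree.

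\subsection{The projection $\rho$}
The first map in \eqref{eq:diagram} is defined on $S^+_{k+1/2}$ by
\[
\rho(g):=\sum_{n\equiv d\ (\mathrm{mod}\ 8)}a_{2^vn}(g)q^n.
\]

\begin{lem}\label{l:injective}
The map $\rho$ is injective.
\end{lem}
\begin{proof}
Multiplying an index by the square of an odd prime changes neither its $2$-adic valuation nor its odd part modulo $8$. So by \eqref{eq:Tp2}, the kernel of $\rho$ is stable under all the $T(p^2)$. Distinct elements of $\cB_{2k}$ have distinct systems of eigenvalues at the odd primes. If the kernel were nonzero, it would therefore contain some $g_f$.

Choose $D'$ for this $f$ as in Theorem \ref{t:FH}. The fundamental discriminants $D$ and $D'$ have the same sign and generate the same extension of $\QQ_2$. It follows that $\abs{D'}=2^vd'$ with $d'\equiv d\pmod8$. By Theorem \ref{t:KZ},
\[
a_{d'}(\rho(g_f))=a_{\abs{D'}}(g_f)\neq0,
\]
a contradiction.
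\end{proof}

In the next lemma only $\rho(g)$ is assumed to be integral. The form $g$ itself may have large powers of $2$ in its denominators.

\begin{lem}\label{l:degree}
Let $g\in S^+_{k+1/2}$ and suppose that $h:=\rho(g)$ lies in $\ZZ[[q]]$. Then $\overline{h}$ lies in $\cF$ and has degree at most $64k+32$ in $\Delta$.
\end{lem}
\begin{proof}
Put $g_1=g|U^v$, which lies in $M_{k+1/2}(8,\chi_8^v)$ by \eqref{eq:operators}. Orthogonality of the characters modulo $8$ gives
\[
4h=g_1-g_1|U|V+\sum_{\xi\in\{\chi_{-4},\chi_8,\chi_{-8}\}}\xi(d)\,g_1\otimes\xi.
\]
By \eqref{eq:operators} again, $h\in M_{k+1/2}(2^9,\chi_8^v)$. So $h^4$ is a form of weight $4k+2$ on $\Gamma_0(2^9)$. Lemma \ref{l:level} shows that $\overline{h}^{\,4}$ is a polynomial in $\Delta$ of degree at most $64(4k+2)$.

The series $\overline{h}^{\,4}$ is supported on multiples of $4$, so only powers of $\Delta^4$ occur in this polynomial. Fourth roots are unique in $\FF_2[[q]]$. Thus $\overline{h}$ is a polynomial in $\Delta$ of degree at most $16(4k+2)$. It lies in $\cF$ because it is supported on odd exponents.
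\end{proof}

\subsection{Proof of Theorem \ref{t:main}(1)}
Define
\[
V:=\{g\in S^+_{k+1/2}\cap\QQ[[q]]\mid a_{\abs{D}m^2}(g)=0\text{ for all odd }m\}.
\]
Since $S^+_{k+1/2}$ has a rational basis, $V\otimes\CC$ is the subspace of $S^+_{k+1/2}$ defined by the same conditions. By Theorem \ref{t:KZ}, it contains $g_f$ whenever $L(f\otimes\chi_D,k)=0$. Hence $Z(k,D)\leq\dim V$.

Let $\Lambda:=\rho(V)\cap\ZZ[[q]]$. The elements of $\rho(V)$ have bounded denominators and are determined by a fixed finite set of coefficients. So $\Lambda$ is a lattice in $\rho(V)$, and its rank is $\dim V$ by Lemma \ref{l:injective}. By construction $\Lambda\cap2\ZZ[[q]]=2\Lambda$. The image $W$ of $\Lambda$ in $\FF_2[[q]]$ therefore has dimension $\dim V$.

By Lemma \ref{l:degree}, each $h\in W$ lies in $\cF$ and has degree at most $64k+32$. It is supported on the class $d$ modulo $8$, and $a_{dm^2}(h)=0$ for all odd $m$. Lemma \ref{l:square} gives $T_dW=0$. By Proposition \ref{p:order}, $T_d\neq0$ and
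\[
\ord(T_d)=\sum_{p\mid d}\ord(T_p)\leq\lambda(D).
\]
Lemma \ref{l:kernel} now yields
\[
Z(k,D)\leq\dim W\leq\tfrac32\lambda(D)\sqrt{64k+32}\leq13\lambda(D)\sqrt{k},
\]
where the last step uses $k\geq3$.\qed

\subsection{Proof of Corollary \ref{c:main}}
For $k\geq8$ we have $\abs{\cB_{2k}}\gg k$, so that $z(k,D)\ll\lambda(D)/\sqrt{k}$. If $D$ has $r\geq1$ odd prime factors, each of them is at most $3^{1-r}\abs{D}$. Thus
\[
\lambda(D)\leq\tfrac32\,r\,3^{(1-r)/2}\sqrt{\abs{D}}\ll\sqrt{\abs{D}},
\]
which proves \eqref{eq:each}.

For the averages, we combine the theorem with the trivial bound $z(k,D)\leq1$. The condition $e(p)\geq a$ means that $p\equiv\pm1\pmod{2^{a+2}}$. Letting $M$ run over the powers of $2$ with $4\leq M\leq4\sqrt{k}$, we obtain
\begin{equation}\label{eq:truncated}
z(k,D)\ll\frac{1}{\sqrt{k}}\sum_{\substack{p\mid D\\ p\text{ odd}}}\min\bigl(2^{e(p)},\sqrt{k}\bigr)\ll\frac1{\sqrt{k}}\sum_M M\sum_{\substack{p\mid D\\ p\equiv\pm1\ (\mathrm{mod}\ M)}}1.
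\end{equation}
There are $O(\log k)$ values of $M$. The Brun--Titchmarsh inequality \cite{MV} gives
\begin{equation}\label{eq:BT}
\#\{p\leq Y\mid p\equiv\pm1\ (\mathrm{mod}\ M)\}\ll\frac{Y}{M\log(Y/M)}\qquad(Y>M).
\end{equation}

The primes $p\leq3M$ with $p\equiv\pm1\pmod M$ have reciprocal sum $O(1/M)$. Applying partial summation and \eqref{eq:BT} to the larger ones, we get
\[
\sum_{\substack{p\leq X\\ p\equiv\pm1\ (\mathrm{mod}\ M)}}\frac1p\ll\frac{\log\log X}{M}\qquad(X\geq10).
\]
A prime $p$ divides at most $X/p$ admissible $D$ with $\abs{D}\leq X$. Summing \eqref{eq:truncated} over these $D$ gives \eqref{eq:all}.

In \eqref{eq:primes} we may assume that $X\geq256$, since otherwise $k$ is bounded. Then $M\leq4\sqrt{X}\leq X^{3/4}$. By \eqref{eq:BT}, there are $O(\pi(X)/M)$ primes $p\leq X$ with $p\equiv\pm1\pmod M$. Summing \eqref{eq:truncated} over the admissible $D$ with $\abs{D}\leq X$ prime gives \eqref{eq:primes}.\qed

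\section{Poincar\'e series of half-integral weight}\label{s:poincare}
The bound just proved can be trivial when $D$ is divisible by a prime that is $2$-adically very close to $\pm1$. We now use odd primes to obtain a result that has no exceptional discriminants.

Let $\ell\geq5$ be prime and put $\Theta:=q\,\frac{d}{dq}$. Recall from \cite{SD} that $E_{\ell-1}$ and $E_{\ell+1}$ have $\ell$-integral coefficients, and that
\begin{equation}\label{eq:hasse}
E_{\ell-1}\equiv1,\qquad E_{\ell+1}\equiv E_2\pmod\ell.
\end{equation}

\begin{lem}\label{l:theta}
Let $r\geq2$ and let $g\in M^+_{r+1/2}$ have $\ell$-integral rational coefficients. Then $\Theta g$ is congruent modulo $\ell$ to a form in $S^+_{r+\ell+1+1/2}$ with $\ell$-integral rational coefficients.
\end{lem}
\begin{proof}
The Serre derivative $\Theta g-\frac{2r+1}{24}E_2g$ is modular of weight $r+2+\frac12$ on $\Gamma_0(4)$, and $E_2(\tau)-4E_2(4\tau)$ is modular of weight $2$ on the same group. Put $c=(2r+1)/6$. Then $\Theta g-cE_2(4\tau)g$ is also modular of weight $r+2+\frac12$, and
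\[
g':=E_{\ell-1}(4\tau)\bigl(\Theta g-cE_2(4\tau)g\bigr)+cE_{\ell+1}(4\tau)g
\]
has weight $r+\ell+1+\frac12$. It lies in the plus space, because $\ell+1$ is even and the Eisenstein factors are series in $q^4$. Its constant term is zero, so it is a cusp form by Subsection \ref{ss:cohen}. Finally, $c$ is $\ell$-integral and $g'\equiv\Theta g\pmod\ell$ by \eqref{eq:hasse}.
\end{proof}

\begin{lem}\label{l:weights}
Let $\ell$ be an odd prime and let $w$ be an even integer with $2w\geq\ell^2-1$. Then $w=a(\ell+1)+b(\ell-1)$ for some integers $a\geq1$ and $b\geq0$.
\end{lem}
\begin{proof}
Choose $1\leq a\leq(\ell-1)/2$ with $a\equiv w/2$ modulo $(\ell-1)/2$. Then $w-a(\ell+1)$ is divisible by $\ell-1$, and it is nonnegative because $a(\ell+1)\leq(\ell^2-1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(2)]
Take $r\in\{2,3\}$ with $r\equiv k\pmod2$, and let $E$ be a fixed nonzero multiple of $\cH_r$ with integer coefficients. Suppose that $P_{k,n}=0$.

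Let $\ell$ be a prime with $5\leq\ell\leq\sqrt{2k-5}$. By Lemma \ref{l:weights} we may write $k-r=a(\ell+1)+b(\ell-1)$ with $a\geq1$ and $b\geq0$. Starting from $E$, apply Lemma \ref{l:theta} $a$ times, and then multiply by $E_{\ell-1}(4\tau)^b$. The result is an $\ell$-integral form $g\in S^+_{k+1/2}$ with
\[
a_n(g)\equiv n^aa_n(E)\pmod\ell.
\]
The left side is zero by \eqref{eq:poincare}. Thus every such $\ell$ divides $na_n(E)$. By Lemma \ref{l:cohen} this integer is nonzero, and
\[
\prod_{5\leq\ell\leq\sqrt{2k-5}}\ell\ \leq\ \abs{na_n(E)}\ \ll\ n^{7/2}.
\]
The prime number theorem now gives
\[
\log n\geq\Bigl(\tfrac{2\sqrt2}{7}-o(1)\Bigr)\sqrt{k}.
\]
Since $2\sqrt2/7>2/5$, we have $n>\exp(\frac25\sqrt{k})$ once $k$ is large.

In particular, if $\abs{D}\leq\exp(\frac25\sqrt{k})$ then $P_{k,\abs{D}}\neq0$. So $a_{\abs{D}}(g_f)\neq0$ for some $f\in\cB_{2k}$, and $L(f\otimes\chi_D,k)\neq0$ by Theorem \ref{t:KZ}.
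\end{proof}

\section{Siegel Poincar\'e series}\label{s:siegel}
The last argument needs only a theta operator, a form congruent to $1$, and one fixed form with nonzero coefficients of polynomial size. All three exist for $\Sp_{2n}(\ZZ)$.

Fix $n\geq2$. For even $k>2n$ and a positive definite half-integral symmetric $n\times n$ matrix $T$, let $P_{k,T}$ be the Siegel Poincar\'e series of weight $k$ and index $T$. It is nonzero exactly when some cusp form $F$ of weight $k$ for $\Sp_{2n}(\ZZ)$ has Fourier coefficient $a_T(F)\neq0$.

\begin{thm}\label{t:siegel}
If $k$ is even and sufficiently large in terms of $n$, then $P_{k,T}\neq0$ whenever
\[
\det(2T)\leq\exp\left(\frac{\sqrt{k}}{n+5}\right).
\]
\end{thm}

We quote two results for the proof.
\begin{enumerate}
\item[(i)] (B\"ocherer--Nagaoka \cite{BN}.) Let $\ell\geq n+3$ be prime. There is an $\ell$-integral form of weight $\ell-1$ for $\Sp_{2n}(\ZZ)$ that is congruent to $1$ modulo $\ell$. For every $\ell$-integral form $F$ of weight $w$, there is an $\ell$-integral cusp form $F'$ of weight $w+\ell+1$ with $a_T(F')\equiv\det(T)a_T(F)\pmod\ell$ for all $T$.
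\item[(ii)] (Nikulin \cite[Corollary 1.12.3]{Nikulin}.) If $8\mid N$ and $N>2n$, then every positive definite even lattice of rank $n$ embeds in some positive definite even unimodular lattice of rank $N$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{t:siegel}]
Let $r$ be the multiple of $4$ with $n<r\leq n+4$. Let $E$ be the sum of the degree $n$ theta series of the positive definite even unimodular lattices of rank $2r$, taken over their finitely many isometry classes. This is a form of weight $r$ with integer coefficients, and $a_T(E)\geq1$ by (ii).

To bound $a_T(E)$ we may take $T=(t_{ij})$ to be Minkowski reduced, so that $\prod_it_{ii}\ll_n\det(2T)$. Each of the lattices has $O_n(t^r)$ vectors of squared length $2t$. Hence $a_T(E)\ll_n\det(2T)^r$.

Suppose that $P_{k,T}=0$, and let $\ell$ be a prime with $n+3\leq\ell\leq\sqrt{2(k-r)}$. By (i) and Lemma \ref{l:weights}, there is an $\ell$-integral cusp form $F$ of weight $k$ with
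\[
0=a_T(F)\equiv\det(T)^aa_T(E)\pmod\ell
\]
for some $a\geq1$. So the product of these primes divides $\det(2T)a_T(E)$, which is nonzero and $O_n(\det(2T)^{n+5})$. By the prime number theorem,
\[
(n+5)\log\det(2T)\geq\bigl(\sqrt2-o(1)\bigr)\sqrt{k}
\]
as $k\to\infty$ with $n$ fixed. For large $k$ the right side exceeds $\sqrt{k}$, which proves the theorem.
\end{proof}

\end{document}
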